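\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\title{Lagrange constants of the multiples of a real number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Einsiedler, Fishman et Shapira ont montr\'e, par des m\'ethodes de rigidit\'e de mesures, que les constantes de Lagrange $c(n\alpha)$ des multiples d'un r\'eel $\alpha$ ont toujours pour borne inf\'erieure $0$. Nous rendons ce th\'eor\`eme effectif~: on a $\min_{n\leq Q}c(n\alpha)\ll\exp(-(\log Q)^{1/1000})$, uniform\'ement en $\alpha$. La preuve repose sur le grand crible et n'utilise pas de th\'eorie ergodique.

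Einsiedler, Fishman and Shapira showed, by measure rigidity, that the Lagrange constants $c(n\alpha)$ of the multiples of a real number $\alpha$ always have infimum $0$. We make this theorem effective: one has $\min_{n\leq Q}c(n\alpha)\ll\exp(-(\log Q)^{1/1000})$, uniformly in $\alpha$. The proof rests on the large sieve and uses no ergodic theory.
\end{abstract}

\maketitle

\section{Introduction}

A number of theorems and conjectures express the principle that the integer multiples of a real number cannot all have small partial quotients. These are conveniently measured by the Lagrange constant
\[
c(\alpha):=\liminf_{q\to\infty}q\|q\alpha\|,
\]
where $\|\cdot\|$ is the distance to the nearest integer. The simplest example is that of a quadratic irrational $\alpha$, for which
\begin{equation}\label{eq:quad}
\frac{c(\alpha)}n\leq c(n\alpha)\ll_\alpha\frac1n\qquad(n\geq1).
\end{equation}
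The lower bound holds trivially for every $\alpha$. Badziahin, Bugeaud, Einsiedler and Kleinbock~\cite{BBEK} proved the upper bound whenever some tail of the sequence of partial quotients of $\alpha$ is recurrent. When $n$ is restricted to the powers of a prime, questions of this kind lead to the $p$-adic Littlewood conjecture, for which we refer to~\cite{MT,EK}.

For arbitrary $\alpha$, Einsiedler, Fishman and Shapira~\cite{EFS} proved that
\begin{equation}\label{eq:efs}
\inf_{n\geq1}c(n\alpha)=0.
\end{equation}
Their proof relies on Lindenstrauss's classification of invariant measures~\cite{L1,L2}; see~\cite{EL} for further results obtained by such methods. It does not say how large $n$ has to be in order to make $c(n\alpha)$ smaller than a given quantity, and to our knowledge no rate valid for all $\alpha$ has been obtained. This is in contrast with the action of integers on the circle, where rigidity was made effective by Bourgain, Lindenstrauss, Michel and Venkatesh~\cite{BLMV}. Results on the circle produce a large partial quotient near the beginning of the expansion of $n\alpha$, whereas $c(n\alpha)$ depends only on its tail.

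We will obtain a rate in~\eqref{eq:efs} from a general statement on sublattices. For a lattice $L\subset\R^2$, let
\[
\lambda(L):=\min_{v\in L\smallsetminus\{0\}}\frac{|v|^2}{\covol(L)},
\]
so that $\lambda(L)\leq2/\sqrt3$. A \emph{system} on $L$, over a set of primes $\cP$, is the choice of a sublattice $L_p\subset L$ of index $p$ for each $p\in\cP$. If $n$ is a product of distinct primes of $\cP$, we put $L_n:=\bigcap_{p\mid n}L_p$, with $L_1=L$. This is a sublattice of index $n$.

\begin{theo}\label{th:main}
There is an effectively computable absolute constant $C$ such that, for every lattice $L\subset\R^2$, every system on $L$ over the set of all primes and every $Q\geq2$, there is a squarefree $n\leq Q$ with
\[
\lambda(L_n)\leq\delta(Q):=C\exp\big(-(\log Q)^{1/1000}\big).
\]
\end{theo}

\begin{remark}
For instance, for every integer $h$, however large, there are $n\leq Q$ and $(u,v)\in\Z^2\smallsetminus\{0\}$ with $u\equiv hv\pmod n$ and $u^2+v^2\leq\delta(Q)n$. The set of all primes cannot be replaced by an arbitrary set of positive density: if $L=\Z[i]$ and $L_p$ is a prime ideal for each $p\equiv1\pmod4$, then every $\lambda(L_n)$ equals $1$.
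\end{remark}

\begin{remark}
The proof shows that a counterexample would have to resemble the one just given. If no $L_n$ has a short vector, then the choices made at small primes leave fewer than $\sqrt p$ possibilities for $L_p$ at many larger primes $p$ (Proposition~\ref{prop:main}). This forces the lattices $L_n$ to have multiplication by one of a few quadratic fields, and inert primes then give a contradiction. The idea of using small commutators to confine such coincidences to a torus is that of the entropy bounds in~\cite{BL,L2}. Proposition~\ref{prop:main} takes the place of the classification of measures.
\end{remark}

Theorem~\ref{th:main} gives the following effective form of~\eqref{eq:efs}, which moreover provides a good approximation at every scale.

\begin{theo}\label{th:lagrange}
Let $\alpha\in\R$ and $Q\geq2$. For every $X\geq Q$, there are a squarefree $n\leq Q$ and an integer $q$ with
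\begin{equation}\label{eq:scale}
1\leq q\leq X\sqrt{\delta(Q)/n},\qquad\|qn\alpha\|\leq\frac{\sqrt{\delta(Q)n}}X.
\end{equation}
Consequently,
\[
\min_{n\leq Q}c(n\alpha)\leq C\exp\big(-(\log Q)^{1/1000}\big).
\]
\end{theo}

We have not tried to optimize the exponent $1/1000$. By the lower bound in~\eqref{eq:quad} it cannot exceed $1$. Our method does not reach a saving of a power of $Q$.

\section{A sieve for sublattices}

\subsection{Lemmas}

We write $|\cdot|$ for the Euclidean norm of a vector or of a $2\times2$ matrix, and also for the cardinality of a set. For matrices we have $|BB'|\leq|B||B'|$ and $|B^{-1}|=|B|/|\det B|$. We denote by $\cP(x)$ the set of primes in $(x/2,x]$, and by $\cD_k(\cP)$ the set of products of $k$ distinct primes of $\cP$. We will often use the bound $|\cD_k(\cP)|\geq(|\cP|/k)^k$, valid for $k\leq|\cP|$. All implied constants are absolute and effective.

\begin{lemma}\label{lem:basis}
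Let $\Lambda\subset\R^2$ be a lattice with $\lambda(\Lambda)\geq\eta$. There is a matrix $B$ with $B\Z^2=\Lambda$ and $|B|^2\leq3\covol(\Lambda)/\eta$. For such a $B$ and every sublattice $\Lambda'\subset\Lambda$ of finite index, we have $\lambda(B^{-1}\Lambda')\geq\eta\lambda(\Lambda')/3$.
\end{lemma}

\begin{proof}
Let $V=\covol(\Lambda)$, and take for the columns of $B$ a reduced basis $v_1,v_2$. Then $\eta V\leq|v_1|^2\leq|v_2|^2$ and $|v_1|^2|v_2|^2\leq\frac43V^2$, so that $|B|^2\leq\frac83V/\eta$. If $v\in B^{-1}\Lambda'$ is non-zero, then
\[
|v|^2\geq\frac{|Bv|^2}{|B|^2}\geq\frac{\eta\lambda(\Lambda')}3[\Lambda:\Lambda'],
\]
and $[\Lambda:\Lambda']$ is the covolume of $B^{-1}\Lambda'$.
\end{proof}

The letters $z$ and $w$ will denote systems on $\Z^2$. We say that a system $z$ over $\cP$ is \emph{$\eta$-round} if $\lambda(z_n)\geq\eta$ for every product $n$ of distinct primes of $\cP$, including $n=1$. If $d$ is squarefree and has no prime factor in $\cP$, we let
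\[
U_d(z,\eta):=\big\{u\subset\Z^2\text{ of index }d:\ \lambda(u\cap z_n)\geq\eta\text{ for all such }n\big\}.
\]
If $B$ is an integer matrix whose determinant has no prime factor in $\cP$, we define a new system $B^*z$ over $\cP$ by
\[
B^*z_n:=\{v\in\Z^2:\ Bv\in z_n\}.
\]
By Lemma~\ref{lem:basis}, we can attach to each $u\in U_d(z,\eta)$ an integer matrix $B$ such that
\begin{equation}\label{eq:rebase}
B\Z^2=u,\qquad|B|^2\leq3d/\eta,\qquad B^*z\text{ is $(\eta^2/3)$-round}.
\end{equation}

We will count these matrices with the large sieve inequality in dimension $4$~\cite[Theorem~1]{H}. It implies that if $\cB\subset\Z^4$ lies in a ball of radius $T\geq1$, and if the points of $\Xi\subset\R^4/\Z^4$ are at mutual distance at least $\rho$, then
\begin{equation}\label{eq:ls}
\sum_{\xi\in\Xi}\Big|\sum_{B\in\cB}e^{2\pi i\,\xi\cdot B}\Big|^2\ll(T+\rho^{-1})^4|\cB|.
\end{equation}
The next lemma combines Montgomery's arithmetic use of this inequality~\cite{M} with a count of congruent pairs, as in Gallagher's larger sieve~\cite{G}. The roundness of $z$ is what makes the frequencies well spaced.

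\begin{lemma}\label{lem:sieve}
Let $x\geq4$, $k\geq1$ and $\cD=\cD_k(\cP(x))$, and let $z$ be an $\eta$-round system over $\cP(x)$. Let $\cB$ be a non-empty set of integer matrices $B$ with $|B|^2\leq3x^{2k}/\eta$, whose determinants have no prime factor in $\cP(x)$. Put
\[
N_d:=|\{B^*z_d:\ B\in\cB\}|,\qquad G:=\sum_{d\in\cD}\frac d{N_d}.
\]
If $G\geq8(11x)^k$, then $|\cB|\ll x^{4k}/(\eta^2G)$.
\end{lemma}

\begin{proof}
For $\ell\in\cP(x)$ and $B,B'\in\cB$, let $K_\ell(B,B')=\ell$ if $B^*z_\ell=B'^*z_\ell$, and $K_\ell(B,B')=-1$ otherwise. We will bound
\[
\Sigma:=\sum_{B,B'\in\cB}\ \sum_{d\in\cD}\ \prod_{\ell\mid d}K_\ell(B,B')
\]
from below and from above.

Fix $B,B'$. Let $j$ be the number of primes $\ell$ with $K_\ell(B,B')=\ell$, let $j'\leq x/2$ be the number of the other primes of $\cP(x)$, and let $e_i$ be the $i$-th elementary symmetric function of the former $j$ primes. The sum over $d$ equals
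\begin{equation}\label{eq:alt}
\sum_{i=0}^k(-1)^i\binom{j'}ie_{k-i}.
\end{equation}
Suppose that $j\geq3k$. For $1\leq i\leq k$ we have $ie_i\geq(j-i+1)\frac x2e_{i-1}$, whence $e_i\geq xe_{i-1}$. Since also $\binom{j'}{i+1}\leq\frac x2\binom{j'}i$, each term of~\eqref{eq:alt} is at most half the previous one in absolute value, and the sum is at least $e_k/2$. If instead $j<3k$, the absolute values of the terms of~\eqref{eq:alt}, one of which is $e_k$, add up to at most
\[
\frac1{k!}\Big(\sum_\ell|K_\ell(B,B')|\Big)^k\leq\frac{(4kx)^k}{k!}\leq(11x)^k.
\]
In both cases~\eqref{eq:alt} is at least $e_k/2-2(11x)^k$. By the Cauchy--Schwarz inequality,
\[
\sum_{B,B'\in\cB}e_k=\sum_{d\in\cD}d\,\big|\{(B,B'):\ B^*z_d=B'^*z_d\}\big|\geq G|\cB|^2,
\]
and so
\begin{equation}\label{eq:lower}
\Sigma\geq\big(G/2-2(11x)^k\big)|\cB|^2\geq G|\cB|^2/4.
\end{equation}

For the upper bound, write $z_\ell$ as the kernel of a linear form $\phi_\ell:\Z^2\to\F_\ell$, and view $\phi_\ell B$ as a non-zero vector of $\F_\ell^2$. We have $B^*z_\ell=B'^*z_\ell$ exactly when $\phi_\ell B$ and $\phi_\ell B'$ are proportional. Consider the two symmetric matrices, indexed by $s,s'\in\F_\ell^2\smallsetminus\{0\}$,
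\[
F_\ell(s,s'):=(\ell+1)\mathbf 1_{s'\in\F_\ell s}-1,\qquad
\widetilde F_\ell(s,s'):=\ell^2\mathbf 1_{s'=s}-1=\sum_{h\in\F_\ell^2\smallsetminus\{0\}}e^{2\pi i\,h\cdot(s-s')/\ell}.
\]
Thus $K_\ell(B,B')=F_\ell(\phi_\ell B,\phi_\ell B')$. As there are $\ell+1$ lines in $\F_\ell^2$, the matrix $F_\ell$ is positive semidefinite. So is $\widetilde F_\ell-F_\ell$, because the matrix $(\mathbf 1_{s'\in\F_\ell s})$ has operator norm $\ell-1$. It follows that $\bigotimes_{\ell\mid d}\widetilde F_\ell-\bigotimes_{\ell\mid d}F_\ell$ is positive semidefinite, and therefore
\[
\Sigma\leq\sum_{d\in\cD}\ \sum_{(h_\ell)_{\ell\mid d}}\Big|\sum_{B\in\cB}\prod_{\ell\mid d}e^{2\pi i\,h_\ell\cdot(\phi_\ell B)/\ell}\Big|^2,
\]
where each $h_\ell$ runs over $\F_\ell^2\smallsetminus\{0\}$.

The products over $\ell\mid d$ are characters of the additive group $M_2(\Z)\simeq\Z^4$. They are pairwise distinct, since $B\mapsto(\phi_\ell B)_\ell$ maps $M_2(\Z)$ onto $\prod_{\ell\in\cP(x)}\F_\ell^2$. Take two of them, attached to $d$ and $d'$, and let $m=[d,d']\leq x^{2k}$. Both are trivial on the matrices whose columns lie in $z_m$. Hence every representative in $\R^4$ of the difference of their frequencies is a non-zero element of $z_m^\vee\times z_m^\vee$, where $z_m^\vee$ is the dual lattice. Now $z_m^\vee$ is the image of $m^{-1}z_m$ under a quarter turn, so its non-zero vectors have length at least $\sqrt{\eta/m}\geq\eta^{1/2}x^{-k}$. By~\eqref{eq:ls} we get $\Sigma\ll x^{4k}\eta^{-2}|\cB|$, and the lemma follows from~\eqref{eq:lower}.
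\end{proof}

\subsection{Main counting estimate}

From now on $y$ is an integer larger than a suitable absolute constant. The terms $o(1)$ tend to $0$ as $y\to\infty$, effectively and uniformly in all other data. We set
\[
\eps:=e^{-y},\qquad\eta_2:=\eps^2/3,\qquad\eta_1:=\eta_2^2/3,\qquad\eta_0:=\eta_1^2/3\geq e^{-9y},
\]
\[
Y:=y^y,\qquad R:=Y^{y^5}=y^{y^6},\qquad Z:=R^{960},\qquad t:=R^{479}=Z^{1/2}/R,
\]
and we use three disjoint sets of primes,
\[
\cP_0:=\cP(y^6),\qquad\cP_1:=\cP(y^{480}),\qquad\cP_2:=\cP(Z).
\]
Note that $\eta_i=Y^{o(1)}$ and $|\cP_2|=ZR^{o(1)}$. By the prime number theorem, the number of systems on $\Z^2$ over $\cP(x)$ is
\begin{equation}\label{eq:types}
\prod_{\ell\in\cP(x)}(\ell+1)=e^{(1/2+o(1))x}\qquad(x\geq y).
\end{equation}

We first save a small power over the trivial bound by a second moment argument.

\begin{lemma}\label{lem:first}
For every system $w$ over $\cP_0$, the mean of $|U_d(w,\eta_1)|$ over $d\in\cD_y(\cP_1)$ is at most $Y^{472+o(1)}$.
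\end{lemma}

\begin{proof}
We have $|\cD_y(\cP_1)|\geq Y^{479-o(1)}$, so it suffices to show that there are at most $Y^{951+o(1)}$ pairs $(d,u)$ with $u\in U_d(w,\eta_1)$. Such a pair is determined by the columns $v_1,v_2$ of the matrix $B$ in~\eqref{eq:rebase}. Since $d\leq Y^{480}$, they lie in $[-S,S]^2$, where
\[
S:=\big\lceil(3Y^{480}/\eta_1)^{1/2}\big\rceil,\qquad Y^{240}\leq S\leq Y^{240+o(1)}.
\]
Fix a vector $v_2$ which occurs. We will show that the possible $v_1$ form a proportion at most $Y^{-9+o(1)}$ of the integer points of $[-S,S]^2$, which is enough.

Let $n$ be the product of the primes $\ell\in\cP_0$ with $v_2\in w_\ell$. Then $(0,1)\in B^*w_n$. As $B^*w$ is $\eta_0$-round, we get $n\leq1/\eta_0\leq e^{9y}$, so $n$ has at most $9y$ prime factors. Let $\cM$ be the set of $m\in\cD_{10y}(\cP_0)$ coprime to $n$, and put $M:=Y^{60}$ and $J:=Y^{29}$. The elements of $\cM$ lie in $[2^{-10y}M,M]$, and $|\cM|\geq Y^{50-o(1)}$. Thus
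\[
\sigma:=\sum_{m\in\cM}\frac1m\geq Y^{-10-o(1)}.
\]
For $m\in\cM$ and $v\in\Z^2$, define
\[
f_m(v):=\sum_{1\leq j\leq J}\Big(\mathbf 1_{v+jv_2\in w_m}-\frac1m\Big).
\]
The vector $v_2$ generates the cyclic group $\Z^2/w_m$, and $J<m$, so $|f_m|\leq1$. If $v_1$ occurs together with $v_2$, then $(1,j)\notin B^*w_m$ for $1\leq j\leq J$, because $1+J^2<\eta_0m$. This means that $v_1+jv_2\notin w_m$, and so
\begin{equation}\label{eq:dev}
\sum_{m\in\cM}f_m(v_1)=-J\sigma.
\end{equation}

Let $m,m'\in\cM$ and $r=(m,m')$. Since $v_2$ generates $\Z^2/w_{[m,m']}$, the conditions $v+jv_2\in w_m$ and $v+j'v_2\in w_{m'}$ are compatible exactly when $j\equiv j'\pmod r$, and they then define a set of density $r/(mm')$. There are at most $J(J/r+1)$ such pairs $(j,j')$. Hence the mean value of $f_mf_{m'}$ over $\Z^2$ is at most $Jr/(mm')$. This function has period $mm'\leq M^2$ in each coordinate, so its mean over $[-S,S]^2$ differs from the latter by $O(M^2/S)$. The mean of $(\sum_{m\in\cM}f_m)^2$ over $[-S,S]^2$ is therefore at most
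\[
J\sum_{m,m'\leq M}\frac{(m,m')}{mm'}+O\Big(\frac{M^4}S\Big)\leq J(1+\log M)^3+O(1).
\]
It follows that~\eqref{eq:dev} holds for a proportion at most $Y^{o(1)}/(J\sigma^2)\leq Y^{-9+o(1)}$ of the points, as required.
\end{proof}

The large sieve turns this saving into a bound slightly below the square root.

\begin{prop}\label{prop:main}
Let $z$ be an $\eta_2$-round system over $\cP_0\cup\cP_1$. Then $|U_p(z,\eta_2)|\leq t$ for at least half of the primes $p\in\cP_2$.
\end{prop}

\begin{proof}
To each pair $(p,u)$ with $p\in\cP_2$ and $u\in U_p(z,\eta_2)$, attach a matrix $B$ as in~\eqref{eq:rebase}. These matrices are distinct, they satisfy $|B|^2\leq3Z/\eta_2$, and the systems $B^*z$ are $\eta_1$-round. We sort them according to the restriction $w$ of $B^*z$ to $\cP_0$. By~\eqref{eq:types} there are at most $e^{y^6}=R^{o(1)}$ classes.

Let $\cB$ be a non-empty class. We apply Lemma~\ref{lem:sieve} to it, with the restriction of $z$ to $\cP_1$ and with $x=y^{480}$, $k=y^6$, so that $x^{2k}=Z$. If $d\in\cD_k(\cP_1)$ is written as a product of $y^5$ elements $d_i\in\cD_y(\cP_1)$, then $B^*z_{d_i}\in U_{d_i}(w,\eta_1)$ for every $B\in\cB$. Hence
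\[
\log N_d\leq\sum_{i=1}^{y^5}\log|U_{d_i}(w,\eta_1)|.
\]
Choose $d$, and then its ordered factorization, uniformly at random. Each $d_i$ is then uniform in $\cD_y(\cP_1)$. By Lemma~\ref{lem:first} and the concavity of the logarithm, the mean of $\log N_d$ is at most $(472+o(1))\log R$. Moreover $d\geq(x/2)^k=R^{480-o(1)}$ and $|\cD_k(\cP_1)|\geq R^{474-o(1)}$. The inequality between arithmetic and geometric means now gives
\[
G\geq R^{474+480-472-o(1)}=R^{482-o(1)}.
\]
This exceeds $8(11x)^k=R^{480+o(1)}$, and so $|\cB|\leq Z^2R^{-482+o(1)}$. Summing over the classes, we obtain
\[
\sum_{p\in\cP_2}|U_p(z,\eta_2)|\leq ZR^{478+o(1)}=|\cP_2|R^{478+o(1)},
\]
from which the claim follows.
\end{proof}

\subsection{Construction of an endomorphism}

We next combine Proposition~\ref{prop:main} with the pigeonhole principle. Put
\[
A:=\exp(2y^{480}),\qquad H:=3A/\eps,
\]
and note that $Z=A^{o(1)}$ and $\eps=A^{o(1)}$.

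\begin{corol}\label{cor:endo}
Let $(\Lambda_p)$ be a system on a lattice $\Lambda$ over the primes $p\leq A$. Assume that $\lambda(\Lambda_n)\geq\eps$ for every squarefree $n\leq A^3$ composed of these primes. Then there is a linear map $g$ of $\R^2$ with $g\Lambda\subset\Lambda$ and $|g|\leq H$, whose characteristic polynomial is irreducible over $\Q$, and such that $g\Lambda_p\subset\Lambda_p$ for at least $|\cP_2|/(4t)$ primes $p\in\cP_2$.
\end{corol}

\begin{proof}
We may suppose that $\covol(\Lambda)=1$. For each prime $a\in\cP(A)$, let $B_a$ be the matrix given by Lemma~\ref{lem:basis} for the lattice $\Lambda_a$ and $\eta=\eps$. Define a system $z^a$ on $\Z^2$, over $\cP_0\cup\cP_1\cup\cP_2$, by $z^a_n:=B_a^{-1}\Lambda_{an}$. Then
\begin{equation}\label{eq:za}
\lambda(z^a_n)\geq\eta_2\qquad(n\leq A^2).
\end{equation}
By~\eqref{eq:types}, the number of systems over $\cP_0\cup\cP_1$, and the product of the primes in this set, are both at most $A^{1/2}$. Since $|\cP(A)|\geq2tA^{1/2}$, we can find $2t$ primes $a$ for which the systems $z^a$ have the same restriction $z$ to $\cP_0\cup\cP_1$. By~\eqref{eq:za}, $z$ is $\eta_2$-round, and $z^a_p\in U_p(z,\eta_2)$ for each of these $a$ and every $p\in\cP_2$.

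By Proposition~\ref{prop:main}, for at least half of the primes $p\in\cP_2$ the $2t$ lattices $z^a_p$ take at most $t$ values, so that at least $t$ pairs of them coincide. There are fewer than $2t^2$ pairs in all. Hence there are $a\neq a'$ with $z^a_p=z^{a'}_p$ for at least $|\cP_2|/(4t)$ primes $p\in\cP_2$. Set
\[
g:=aB_{a'}B_a^{-1}.
\]
Since $a\Lambda\subset\Lambda_a$, we have $g\Lambda\subset\Lambda_{a'}\subset\Lambda$. In the same way $g\Lambda_p\subset B_{a'}z^a_p=\Lambda_{a'p}\subset\Lambda_p$ for the primes $p$ just found. Also $|g|\leq3\sqrt{aa'}/\eps\leq H$. As $|\det g|=aa'$ is not a square, $g$ is not scalar.

Suppose that the characteristic polynomial of $g$ is reducible. Its roots are then integers of absolute value at most $H$. For each of our primes $p$, the map $g$ acts on $\Lambda/\Lambda_p$ as multiplication by one of them. Thus for one root $\theta$ we have $(g-\theta)\Lambda\subset\Lambda_p$ for at least $|\cP_2|/(8t)\geq Z^{1/2}$ primes $p\in\cP_2$. The product of these primes exceeds $A^3$, so it has a divisor $m$ with $A^3/Z<m\leq A^3$. By Lemma~\ref{lem:basis}, there is $v\in\Lambda$ with $|v|^2\leq3/\eps$ and $(g-\theta)v\neq0$. The latter vector lies in $\Lambda_m$, and so
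\[
\lambda(\Lambda_m)\leq\frac{12H^2}{\eps m}\leq\frac{108Z}{\eps^3A}<\eps,
\]
contrary to our assumption.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

We will apply Corollary~\ref{cor:endo} to many of the lattices $L_b$ at once, choosing the prime factors of $b$ in
\[
\cP_3:=\cP(W),\qquad W:=\exp(y^{970}).
\]
These primes are large enough for the following to hold.

\begin{lemma}\label{lem:inert}
In a quadratic field whose discriminant has absolute value at most $4H^2$, at least a third of the primes of $\cP_3$ are inert.
\end{lemma}

\begin{proof}
Let $\chi$ be the character of the field and $D$ its conductor. By~\cite[Theorem~11.16]{MV}, there is an effective $c_1>0$ such that, for $D\leq\exp(2c_1\sqrt{\log x})$,
\[
\sum_{p\leq x}\chi(p)\log p=-\frac{x^\beta}\beta+O\big(xe^{-c_1\sqrt{\log x}}\big),
\]
where the first term is present only if $L(s,\chi)$ has an exceptional real zero $\beta$. Since $\log D\leq5y^{480}$, this applies at $x=W$ and $x=W/2$. The contribution of $\beta$ to the difference is negative, so $\sum_{p\in\cP_3}\chi(p)\log p\leq o(W)$. As $\log p=\log W+O(1)$ on $\cP_3$, we get $\sum_{p\in\cP_3}\chi(p)\leq o(|\cP_3|)$. No prime of $\cP_3$ is ramified, and the lemma follows.
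\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Since $\lambda(L)\leq2/\sqrt3$, we may assume that $Q$ is large. On adjusting $C$, we may also assume that $Q=\exp(y^{1000})$ for an integer $y$. Suppose, for a contradiction, that $\lambda(L_n)\geq\eps=e^{-y}$ for every squarefree $n\leq Q$.

Let $\cN:=\cD_{y^7}(\cP_3)$. For $b\in\cN$ we have $bA^3\leq Q$, and all prime factors of $b$ exceed $A$. We may therefore apply Corollary~\ref{cor:endo} with $\Lambda=L_b$ and $\Lambda_p=L_{bp}$. It provides a map $g_b$ and a set $S_b\subset\cP_2$ such that
\[
|g_b|\leq H,\qquad|S_b|\geq\frac{|\cP_2|}{4t},\qquad g_bL_b\subset L_b,\qquad g_bL_{bp}\subset L_{bp}\quad(p\in S_b),
\]
and such that the subalgebra $E_b:=\Q[g_b]$ of $\End(\Q L)$ is a quadratic field. The order $\Z[g_b]$ has discriminant at most $4H^2$ in absolute value.

We first show that there are fewer than $8t$ distinct subalgebras $E_b$. Suppose that $E_b\neq E_{b'}$, and put
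\[
h:=bg_b,\qquad h':=b'g_{b'},\qquad\kappa:=hh'-h'h.
\]
These maps preserve $L$, since $bL\subset L_b$ and $b'L\subset L_{b'}$. The centralizer of $h$ in $\End(\Q L)$ is $E_b$, so $\kappa\neq0$. By the Cayley--Hamilton theorem we have $h\kappa+\kappa h=(\tr h)\kappa$, which shows that the kernel of $\kappa$ in $\Q L$ is stable under $h$. As $h$ has no rational eigenvector, this kernel is trivial. Thus $\det\kappa$ is a non-zero integer, and $|\det\kappa|\leq4Q^4$ because $|h|,|h'|\leq Q$.

If $p\in S_b\cap S_{b'}$, then $hL_p\subset g_bL_{bp}\subset L_p$, and likewise $h'L_p\subset L_p$. So $L_p/pL$ is a common eigenline of $h$ and $h'$ in $L/pL$. It is annihilated by $\kappa$, whence $p\mid\det\kappa$. We conclude that
\[
|S_b\cap S_{b'}|\leq5\log Q\qquad(E_b\neq E_{b'}).
\]
If there were $8t$ elements of $\cN$ with distinct $E_b$, the union of the corresponding sets $S_b$ would have at least
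\[
8t\cdot\frac{|\cP_2|}{4t}-\binom{8t}2\cdot5\log Q\geq2|\cP_2|-160\,y^{1000}ZR^{-2}>|\cP_2|
\]
elements, which is absurd. This proves our claim.

Now fix one of these subalgebras $E$, with ring of integers $\cO_E$. We show that all the $b\in\cN$ with $E_b=E$ have the same set $I_E$ of prime factors inert in $E$. Suppose that $E_b=E_{b'}=E$, and let $p$ be a prime dividing $b$ but not $b'$. Denote localization at $p$ by a subscript $(p)$. Since $p>4H^2$, we have
\[
\Z_{(p)}[g_b]=\Z_{(p)}[g_{b'}]=(\cO_E)_{(p)}.
\]
This ring therefore preserves both $(L_b)_{(p)}=(L_p)_{(p)}$ and $(L_{b'})_{(p)}=L_{(p)}$. The quotient of these two modules is an $\cO_E$-module with $p$ elements, so $p$ is not inert, as required.

If $I_E$ is empty, then by Lemma~\ref{lem:inert} the $b$ with $E_b=E$ form a proportion at most $(2/3)^{y^7}$ of $\cN$. Otherwise they are all divisible by one fixed prime, and they form a proportion at most $y^7/|\cP_3|$. Summing over $E$, we find
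\[
1\leq8t\Big(\Big(\frac23\Big)^{y^7}+\frac{y^7}{|\cP_3|}\Big).
\]
Since $\log t=479\,y^6\log y$, this is false for large $y$, and the proof is complete.
\end{proof}

\subsection*{Particular case: multiples of a real number}

It remains to specialize Theorem~\ref{th:main} to the lattices which encode the rational approximations to $n\alpha$.

\begin{proof}[Proof of Theorem~\ref{th:lagrange}]
For squarefree $n$, let
\[
L_n:=\big\{\big(nq/X,\ X(nq\alpha-r)\big):\ q,r\in\Z\big\}.
\]
This lattice has covolume $n$, and $L_n=\bigcap_{p\mid n}L_p$. By Theorem~\ref{th:main}, there is a squarefree $n\leq Q$ for which a shortest non-zero vector of $L_n$ satisfies
\[
(nq/X)^2+X^2(nq\alpha-r)^2\leq n\min\big(\delta(Q),2/\sqrt3\big).
\]
Since $X^2\geq2n$, we have $q\neq0$. Changing signs if necessary, we obtain~\eqref{eq:scale}, and in particular $q\|qn\alpha\|\leq\delta(Q)$.

The last assertion is trivial for rational $\alpha$. If $\alpha$ is irrational, we keep $Q$ fixed and let $X\to\infty$ along a sequence on which $n$ is constant. Then $\|qn\alpha\|\to0$, so that $q\to\infty$, and therefore $c(n\alpha)\leq\delta(Q)$.
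\end{proof}

\begin{thebibliography}{BLMV09}

\bibitem[BBEK15]{BBEK}
D. Badziahin, Y. Bugeaud, M. Einsiedler and D. Kleinbock, \emph{On the complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. \textbf{151} (2015), 1647--1662.

\bibitem[BL03]{BL}
J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem[BLMV09]{BLMV}
J. Bourgain, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1705--1722.

\bibitem[dMT04]{MT}
B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. \textbf{143} (2004), 229--245.

\bibitem[EFS11]{EFS}
M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011), 14--35.

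\bibitem[EK07]{EK}
M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. \textbf{143} (2007), 689--702.

\bibitem[EL23]{EL}
M. Einsiedler and E. Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, preprint, 2023.

\bibitem[Gal71]{G}
P. X. Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18} (1971), 77--81.

\bibitem[Hux68]{H}
M. N. Huxley, \emph{The large sieve inequality for algebraic number fields}, Mathematika \textbf{15} (1968), 178--187.

\bibitem[Lin06a]{L1}
E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. (2) \textbf{163} (2006), 165--219.

\bibitem[Lin06b]{L2}
E. Lindenstrauss, \emph{Adelic dynamics and arithmetic quantum unique ergodicity}, Current developments in mathematics 2004, Int. Press, 2006, 111--139.

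\bibitem[Mon68]{M}
H. L. Montgomery, \emph{A note on the large sieve}, J. London Math. Soc. \textbf{43} (1968), 93--98.

\bibitem[MV07]{MV}
H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number theory I. Classical theory}, Cambridge University Press, 2007.

\end{thebibliography}

\end{document}
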